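\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\pack}{\operatorname{pack}}
\newcommand{\mk}{\operatorname{mk}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\epsilon}

\title{Spatial mixing and deterministic counting: A universal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the running time of deterministic approximate counting on graphs of bounded degree. The known schemes run in time $(n/\eps)^c$, where $c$ grows without bound as correlations decay more slowly. This happens in the hard core model as the activity approaches the uniqueness threshold, and in the monomer-dimer model as the activity increases. Randomized algorithms suffer no such loss.

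We show that the loss can be avoided. Every permissive spin system of bounded degree whose total influence at distance $R$ is $o(1/R)$ has a deterministic FPTAS running in time $O((n/\eps)^{14})$. The degree, the interaction and the rate of decay affect only the constant factor. The theorem covers the hard core model throughout the uniqueness region, the monomer-dimer model at every activity, and all permissive systems with coupling independence, including colorings.

The proof writes a marginal probability as a signed sum over histories of a local process. It then shows that every history that matters has a scale at which its branching and merging can be described with very few bits. We sum over the finer scales exactly, using the recently announced subexponential algorithms for \#3-SAT, and over the coarser scales by a deterministic compression argument.
\end{abstract}

\section{Introduction}

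\subsection{Background}

Two examples have guided the theory of deterministic approximate counting. The \emph{hard core model} on a graph $G$ has partition function $Z=\sum_I\lambda^{|I|}$, where $I$ ranges over independent sets. The \emph{monomer-dimer model} has partition function $Z=\sum_M\gamma^{|M|}$, where $M$ ranges over matchings. An FPTAS is a deterministic algorithm that computes $Z$ within a factor $1\pm\eps$ in time polynomial in $1/\eps$ and the number $n$ of vertices.

Let $\lambda_c(\Delta)=\Delta^\Delta/(\Delta-1)^{\Delta+1}$. Weitz~\cite{Wei} gave an FPTAS for the hard core model on graphs of maximum degree $d$ when $\lambda<\lambda_c(d-1)$. Above this threshold approximation is NP-hard~\cite{Sly,SS}. Bayati, Gamarnik, Katz, Nair and Tetali~\cite{BGKNT} gave an FPTAS for the monomer-dimer model on graphs of bounded degree. Sinclair, Srivastava, \v{S}tefankovi\v{c} and Yin~\cite{SSSY} replaced the degree in both results by the connective constant $\Delta$, the growth rate of the number of self-avoiding walks. More recently, Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ} obtained an FPTAS for every permissive spin system of bounded degree with coupling independence.

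These algorithms share a weakness. If correlations decay at rate $e^{-\alpha}$, they examine local structures of size $m\approx\alpha^{-1}\log(n/\eps)$, and there are exponentially many of these. The exponent of the running time therefore diverges as $\alpha\to0$. For matchings it is $O(\sqrt{\gamma\Delta}\log\Delta)$. The rate of decay behind this bound is optimal, so the factor $\sqrt{\gamma\Delta}$ cannot be removed by a better analysis of the truncated recurrence~\cite{BGKNT,SSSY}. By contrast, Markov chains approximate both partition functions in time $\tilde O(n^2/\eps^2)$ for every fixed degree and every fixed activity in the above ranges~\cite{CLV21,SVV}.

Yin and Zhang~\cite{YZ} recently removed the dependence of the exponent on the degree for the hard core model and some other models. Their exponent still depends on the distance to the threshold. This leaves a basic question. Is there a single polynomial that bounds the cost of deterministic counting wherever correlations decay?

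\subsection{Contributions}

We answer this question affirmatively for graphs of bounded degree. The terms in the following statement are defined in Section~\ref{sec:prelim}.

\begin{theorem}[\textbf{Main}]\label{thm:main}
Fix a degree bound $d$, a spin system with rational parameters, and a function $\delta$ with $R\,\delta(R)\to0$ as $R\to\infty$. There is a deterministic algorithm with the following guarantee. Let $G$ be a graph with $n$ vertices and maximum degree at most $d$ on which the system is permissive and has influence decay $\delta$. Given $G$ and $\eps\in(0,1)$, the algorithm computes the partition function within a factor $1\pm\eps$ in time
\[
O\bigl((n/\eps)^{14}\bigr).
\]
Only the implied constant depends on $d$, $\delta$ and the spin system.
\end{theorem}

\begin{remark}
The proof uses the recent refutation of the counting Exponential Time Hypothesis~\cite{Ope,Cla}, stated below as Theorem~\ref{thm:sat}. That result is at present available in preprints. We use it as a black box, and only in Lemma~\ref{lem:weights}. The constant in Theorem~\ref{thm:main} is enormous, and we make no claim of practicality.
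\end{remark}

Let $N(v,\ell)$ be the number of self-avoiding walks of length $\ell$ starting at $v$.

\begin{corollary}[\textbf{Hard core model}]\label{cor:hc}
Fix $c>0$, $\Delta>1$ and a rational $\lambda$ with $0<\lambda<\lambda_c(\Delta)$. On graphs with $N(v,\ell)\le c\Delta^\ell$ for all $v$ and $\ell$, the hard core model has an FPTAS running in time $O((n/\eps)^{14})$. In particular, this holds on graphs of maximum degree $d\ge3$ whenever $\lambda<\lambda_c(d-1)$.
\end{corollary}

\begin{corollary}[\textbf{Monomer-dimer model}]\label{cor:md}
For every fixed $d$ and every fixed rational $\gamma>0$, the monomer-dimer model on graphs of maximum degree $d$ has an FPTAS running in time $O((n/\eps)^{14})$.
\end{corollary}

\begin{corollary}[\textbf{Coupling independence}]\label{cor:ci}
For every fixed $d$ and $C$, every fixed spin system with rational parameters has an FPTAS running in time $O((n/\eps)^{14})$ on the graphs of maximum degree $d$ on which it is permissive and $C$-coupling independent.
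\end{corollary}

Corollary~\ref{cor:ci} applies to the following systems; see~\cite[Section 1.1]{CFGZZ} for the proofs or sources of coupling independence.
\begin{itemize}
\item Proper $q$-colorings with $q\ge11d/6$, or with $q\ge1.809d$ and $d\ge125$, or with $q\ge d+3$ on graphs of sufficiently large girth.
\item Antiferromagnetic two-spin systems in the uniqueness regime.
\item The ferromagnetic Ising model in a nonzero field, at every temperature.
\item Permissive systems satisfying the Dobrushin--Shlosman condition.
\end{itemize}
Table~\ref{tab} compares our bound with earlier ones.

\begin{table}[t]
\centering
\begin{tabular}{llc}
\toprule
Model & Previous exponent of $n/\eps$ & This paper\\
\midrule
Hard core, $\lambda\le(1-\beta)\lambda_c(d-1)$ & $O_\beta(1)$ \cite{YZ} & 14\\
Monomer-dimer, activity $\gamma$ & $O(\sqrt{\gamma d}\log d)$ \cite{BGKNT,SSSY} & 14\\
$C$-coupling independence & $d^{O(C(\log(C/b)+\log\log d))}\log q$ \cite{CFGZZ} & 14\\
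\bottomrule
\end{tabular}
\caption{Deterministic approximation on graphs of fixed maximum degree $d$. Here $q$ is the number of spins and $b$ is a lower bound on nonzero marginals.}\label{tab}
\end{table}

\subsection{Techniques}

We need to compute one marginal probability with error about $\eps/n$. The proof has three steps.

First, we show how to \emph{erase} a vertex from a partial configuration. The probability of the configuration is an exact signed combination of probabilities of configurations that differ from it only near that vertex. Most of the weight is on the configuration with the vertex removed. Repeating this gives a signed process that dies out. The marginal is the total weight of its histories, and histories of volume greater than $m=O(\log(n/\eps))$ can be ignored. The constant in this bound on $m$ is the source of the large exponents above. To remove it, we may spend a fixed power of $n/\eps$, but everything else must cost only $2^{\zeta m}$ for an arbitrarily small $\zeta>0$.

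Second, we observe a history once every $\rho$ rounds, and divide each observed configuration into groups of nearby vertices. We show that every history of volume at most $m$ has a scale $\rho$, taken from a fixed finite list, at which the shapes of all its groups have total description length at most $\zeta m$. The positions of the groups may still carry much more information than that. The evolution of one group between two observations is a counting problem of size $O(m)$. Subexponential exact counting solves it in time $2^{\zeta m}$.

Third, we sum over positions. The groups of a history form a tree, so this would be a dynamic program if groups did not interact. We reduce their interaction to a product of bounded pairwise factors. We then compress each entry of the dynamic program to a short list, measuring the error against the program with the interaction omitted. The second step ensures that omitting the interaction costs only a factor $2^{\zeta m}$.

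\subsection{Related work}

Besides correlation decay, the main routes to deterministic counting are polynomial interpolation~\cite{Bar,PR}, linear programs derived from couplings~\cite{Moi,CFGZZ}, and enumeration of the random choices of a local sampler~\cite{FGWWY}. All of them enumerate structures of logarithmic size, and their exponents depend on the parameters.

The closest work is that of Yin and Zhang~\cite{YZ}. They compress sums of products greedily, using inner products computed by dynamic programming. Our Lemma~\ref{lem:compress} adapts their method to arithmetic circuits. A related idea appears in the representative weight functions of Lokshtanov, Saurabh and Zehavi~\cite{LSZ}. Yin and Zhang work at high temperature and reach the threshold by analytic extrapolation, which raises the running time to a power depending on the gap. Their results allow unbounded degree, which ours do not. Likewise, Corollary~\ref{cor:hc} does not cover the unbounded degree families treated in~\cite{SSSY}.

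Our erasure rule reveals the spins on a sphere in random order. This device is due to Chen, Liu, Mani and Moitra~\cite{CLMM}, and is the basis of the linear program in~\cite{CFGZZ}. Here it yields an exact linear identity. Davies and Tan~\cite{DT}, building on Anand and Jerrum~\cite{AJ}, also correct a local approximation by signed terms, in a randomized sampler for two-spin systems. Consequences of subexponential \#SAT for parameterized algorithms are developed by Kundu, Panolan, Saurabh, Xue and Zehavi~\cite{KPSXZ}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spin systems and pinnings}

A spin system is given by a symmetric matrix $A\in\mathbb Q_{\ge0}^{q\times q}$ and a vector $\lambda\in\mathbb Q_{>0}^q$. On a graph $G=(V,E)$, a configuration $\sigma\in[q]^V$ has weight
\[
w(\sigma)=\prod_{v\in V}\lambda(\sigma_v)\prod_{uv\in E}A(\sigma_u,\sigma_v).
\]
The partition function is $Z=\sum_\sigma w(\sigma)$, and the Gibbs distribution is $\mu=w/Z$. We fix an ordering of $V$ and assume $d\ge2$. The ball and the sphere of radius $R$ about $u$ are denoted by $B_R(u)$ and $S_R(u)$.

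A \emph{pinning} $\tau$ assigns spins to a set $\dom\tau$ of vertices. We view it as a set of vertex-spin pairs and write disjoint unions with $+$. It is \emph{feasible} if $A(\tau_u,\tau_v)>0$ for each edge $uv$ inside $\dom\tau$. We write $\mu(\tau)$ for the probability of extending $\tau$, $\mu^\tau$ for the conditional distribution, and $\mu^\tau_v$ for its marginal at $v$.

The system is \emph{permissive} on $G$ if, for every vertex and every assignment to its neighbors, some spin at that vertex has positive weight on all incident edges. Feasible pinnings can then be extended greedily, so $\tau$ is feasible exactly when $\mu(\tau)>0$. There is also a constant $b>0$, depending only on $d,A,\lambda$, such that
\begin{equation}\label{eq:b}
\mu^\tau_v(a)\ge b\qquad\text{whenever $\tau+(v,a)$ is feasible.}
\end{equation}
To see this, condition further on $S_2(v)$. The spin $a$ remains feasible, and its conditional probability takes one of finitely many positive values.

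\subsection{Decay of total influence}

\begin{definition}[\textbf{Influence decay}~\cite{CLMM,CFGZZ}]
The system has \emph{influence decay} $\delta$ on $G$ if
\[
\sum_{w\in S_R(u)}\dtv\bigl(\mu_w^{\tau+(u,a)},\mu_w^{\tau+(u,a')}\bigr)\le\delta(R)
\]
for all $R\ge1$ and all feasible pinnings $\tau+(u,a)$ and $\tau+(u,a')$.
\end{definition}

The system is \emph{$C$-coupling independent} if, for any two pinnings that differ only in the spin of one vertex, the conditional distributions can be coupled with expected Hamming distance at most $C$. In this definition infeasible pinnings are allowed, and edges between pinned vertices are ignored. It is proved in~\cite[Section 3]{CFGZZ} that this implies influence decay $\delta(R)=2C\,2^{-\lceil R/2C\rceil}$. Corollary~\ref{cor:ci} therefore follows from Theorem~\ref{thm:main}.

\subsection{From probabilities to the partition function}\label{sec:reduce}

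Find a feasible configuration $\sigma$ greedily, and let $\pi_i$ be its restriction to the vertices before the $i$th vertex $v_i$. Then
\[
Z=w(\sigma)\Big/\prod_{i=1}^n\mu^{\pi_i}_{v_i}(\sigma_{v_i}).
\]
By~\eqref{eq:b}, it suffices to compute each of these $n$ marginals with additive error $\eps'=b\eps/(4n)$.

\subsection{Subexponential exact counting}

\begin{theorem}[\cite{Ope,Cla}; see also {\cite[Corollary 2]{Ring}}]\label{thm:sat}
For every $\zeta>0$, there is a deterministic algorithm that counts the satisfying assignments of a 3-CNF formula on $N$ variables in time $2^{\zeta N}$ times a polynomial in the length of the formula.
\end{theorem}

Introducing a variable for each gate preserves the number of solutions. Hence, for every $\zeta>0$, the accepted inputs of a Boolean circuit with $S$ inputs and binary gates in total can be counted in time $O(2^{\zeta S})$.

\section{A signed process on pinnings}\label{sec:process}

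Fix a feasible pinning $\pi$ and put $\nu=\mu^\pi$. In Sections~\ref{sec:process}--\ref{sec:sum}, pinnings involve only vertices outside $\dom\pi$ and are feasible together with $\pi$. Our goal is to compute $\nu(\tau_0)$, where $\tau_0$ pins a single vertex $v$. Constants may depend on $d,A,\lambda,\delta$.

\begin{lemma}[\textbf{Erasure}]\label{lem:erase}
There are constants $D$, $\theta\in(1,2]$ and $\kappa\in(0,1)$ with the following property. Put $\Phi(\tau)=\theta^{|\tau|}\nu(\tau)$. For every pinning $\tau$ and every $u\in\dom\tau$, there are rational numbers $c_u(\tau,\tau')$ such that
\[
\nu(\tau)=\sum_{\tau'}c_u(\tau,\tau')\nu(\tau')
\qquad\text{and}\qquad
\sum_{\tau'}|c_u(\tau,\tau')|\Phi(\tau')\le\kappa\,\Phi(\tau).
\]
The coefficient vanishes unless $\tau'$ is obtained from $\tau$ by unpinning $u$ and then pinning some vertices of $B_D(u)$. In that case it is computed in constant time from the restrictions of $G,\pi,\tau,\tau'$ to $B_D(u)$, and it belongs to a finite set independent of $G$.
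\end{lemma}

\begin{proof}
Choose $R\ge2$ with $2b^{-2}\delta(R)(1+R\ln d)\le1/2$. Then choose $k$ so large that
\[
\eta:=2^{1-k}b^{-2}<\frac1{4s},\qquad\text{where }s:=kd^R+1.
\]
Set $D=kR+2$, $\theta=1+1/s$ and $\kappa=(1+4\eta)/\theta<1$.

\emph{A local reference measure.} Write $\tau=\tau^\circ+(u,a_0)$. Restrict $\pi+\tau^\circ$ to $B_D(u)$ and extend it greedily to all of $S_D(u)$. Let $\tilde\nu$ be $\mu$ conditioned on the result. Within $B_D(u)$, this measure depends only on the data in that ball. Since it is a conditioning of $\mu$, it satisfies~\eqref{eq:b} and has influence decay $\delta$.

Let $\xi$ assign spins to some vertices of $B_{kR}(u)$ that $\pi+\tau^\circ$ leaves free. These vertices have all their neighbors in $B_{D-1}(u)$. Thus $\tilde\nu(\xi)>0$ if and only if $\nu(\tau^\circ+\xi)>0$. For such $\xi$, define
\[
r(\xi)=\frac{\nu(\tau^\circ+\xi)}{\tilde\nu(\xi)},\qquad
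I(\xi,x,a)=r(\xi+(x,a))-r(\xi).
\]
For a free vertex $x\in B_{kR}(u)$, with $a$ ranging over its feasible spins, we have
\begin{equation}\label{eq:mart}
r(\xi)=\sum_a\tilde\nu^\xi_x(a)\,r(\xi+(x,a)),\qquad
\frac{r(\xi+(x,a))}{r(\xi)}=\frac{\nu_x^{\tau^\circ+\xi}(a)}{\tilde\nu_x^\xi(a)}\in[b,b^{-1}].
\end{equation}
Now let $x\in B_{(k-1)R}(u)$. If all of $S_R(x)$ is pinned, the two marginals in the last ratio coincide, and so $I(\xi,x,a)=0$.

\emph{Moving an increment outwards.} Otherwise, take a free $w\in S_R(x)$, and put $P=\tilde\nu_w^{\xi+(x,a)}$ and $Q=\tilde\nu_w^\xi$. These distributions have the same support, since $w$ and $x$ are not adjacent. Expand both terms of $I(\xi,x,a)$ at $w$ by~\eqref{eq:mart}. As $\sum_e(P(e)-Q(e))=0$, we get
\begin{equation}\label{eq:step}
I(\xi,x,a)=\sum_eP(e)\,I(\xi+(w,e),x,a)+\sum_e(P(e)-Q(e))\,I(\xi,w,e).
\end{equation}
Average this identity over the free vertices $w\in S_R(x)$. Apply it again to the terms of the first sum, and continue until the sphere is pinned and those terms vanish. The result is an identity
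\begin{equation}\label{eq:move}
I(\xi,x,a)=\sum_jc_j\,I(\xi_j,x_j,a_j),
\end{equation}
where $x_j\in S_R(x)$, each $\xi_j$ extends $\xi$ within $S_R(x)$, and the $c_j$ depend only on $\tilde\nu$.

We bound $\sum_j|c_j|r(\xi_j)$. Let $N\le d^R$ be the initial number of free vertices on the sphere. Let $\xi^{(i)}$ be the random extension of $\xi$ after $i$ of them have been revealed, in uniformly random order and with spins drawn from $\tilde\nu^{\xi+(x,a)}$. By~\eqref{eq:mart}, $r(\xi^{(i)}+(x,a))$ is a martingale. Hence
\[
\mathbb E\,r(\xi^{(i)})\le b^{-1}r(\xi+(x,a))\le b^{-2}r(\xi).
\]
At every stage, $Q$ is a mixture of the marginals obtained by pinning $x$. So influence decay gives $\sum_w\|P-Q\|_1\le2\delta(R)$. Therefore
\[
\sum_j|c_j|r(\xi_j)\le\sum_{i=0}^{N-1}\frac{2\delta(R)}{N-i}\,\mathbb E\,r(\xi^{(i)})\le\frac12r(\xi).
\]

\emph{The erasure rule.} Starting from $I(\emptyset,u,a_0)$, apply~\eqref{eq:move} for $k$ generations. This gives
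\[
\nu(\tau)=\tilde\nu_u(a_0)\nu(\tau^\circ)+\tilde\nu_u(a_0)\sum_jc_j\bigl[r(\xi_j+(x_j,a_j))-r(\xi_j)\bigr],
\]
with $|\xi_j|\le kd^R$ and $\sum_j|c_j|r(\xi_j)\le2^{-k}\nu(\tau^\circ)$. Substituting the definition of $r$ gives the coefficients $c_u(\tau,\tau')$, and they have the required locality.

By~\eqref{eq:mart} and~\eqref{eq:b}, the absolute values of all terms other than the first add up to at most
\[
(1+b^{-1})2^{-k}\nu(\tau^\circ)\le\eta\,\nu(\tau).
\]
The first term is therefore at most $(1+\eta)\nu(\tau)$. It pins $|\tau|-1$ vertices, and each other term pins at most $s$ more. Since $\theta^s<3$,
\[
\sum_{\tau'}|c_u(\tau,\tau')|\Phi(\tau')\le\theta^{|\tau|-1}(1+\eta+3\eta)\nu(\tau)=\kappa\Phi(\tau).\qedhere
\]
\end{proof}

Color $V$ greedily with a constant number $\chi$ of colors, so that vertices of the same color are more than $2D$ apart. A \emph{round} consists of $\chi$ steps. In step $i$ we apply Lemma~\ref{lem:erase} once at each currently pinned vertex of color $i$. These erasures act on disjoint balls. Let $T(\tau,\tau')$ be the sum, over all ways in which a round leads from $\tau$ to $\tau'$, of the product of the coefficients. In particular, $T(\emptyset,\emptyset)=1$.

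Let $H$ be the graph on $V$ that joins vertices at distance at most $\chi D$ in $G$. Let $\Lambda$ be a constant exceeding its maximum degree. \emph{From here to the end of Section~\ref{sec:sum}, distances and balls refer to $H$.}

\begin{lemma}\label{lem:round}
\begin{enumerate}
\item[(a)] $\nu(\tau)=\sum_{\tau'}T(\tau,\tau')\nu(\tau')$ and $\sum_{\tau'}|T(\tau,\tau')|\Phi(\tau')\le\kappa^{|\tau|}\Phi(\tau)$.
\item[(b)] If $T(\tau,\tau')\ne0$, every vertex of $\tau'$ is within distance $1$ of a vertex of $\tau$.
\item[(c)] If $\tau_1$ and $\tau_2$ are more than distance $2$ apart, then $T(\tau_1+\tau_2,\cdot)$ is the product of $T(\tau_1,\cdot)$ and $T(\tau_2,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each vertex of $\tau$ stays pinned until its color is reached, so a round contains at least $|\tau|$ erasures. Part (a) follows from Lemma~\ref{lem:erase}. Every vertex read or changed during the round is within distance $\chi D$ of $\dom\tau$ in $G$. This gives (b) and (c).
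\end{proof}

A \emph{history} is a sequence $(\tau_t)_{t\ge0}$ that starts at $\tau_0$, is eventually empty, and has nonzero \emph{weight} $\prod_tT(\tau_t,\tau_{t+1})$. Its \emph{volume} is $\sum_t|\tau_t|$.

\begin{lemma}\label{lem:trunc}
The total weight of the histories of volume at most $m$ differs from $\nu(\tau_0)$ by at most $2\kappa^m$.
\end{lemma}

\begin{proof}
Expand $\nu(\tau_0)$ for $m+1$ rounds by Lemma~\ref{lem:round}(a). The same lemma gives
\[
\sum_{\tau_1,\dots,\tau_{m+1}}\Phi(\tau_{m+1})\prod_{t=0}^{m}\kappa^{-|\tau_t|}\,|T(\tau_t,\tau_{t+1})|\le\Phi(\tau_0)\le2.
\]
Since $\nu\le\Phi$, the sequences with $\sum_{t\le m}|\tau_t|>m$ contribute at most $2\kappa^m$ in absolute value. Every other sequence has reached the empty pinning, so it is a history of volume at most $m$.
\end{proof}

\section{Choosing a scale}\label{sec:scale}

Let $K$ be a large integer, to be fixed at the end. For $1\le j\le49K^2$, define
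\[
\ell_j=4(36K)^{j-1},\qquad\rho_j=K\ell_j,\qquad g_j=3\rho_j.
\]
Note that $\ell_{j+1}/2=6g_j$. We omit the subscript when only one scale is involved. We always assume $m\ge m_0$, where $m_0$ is a sufficiently large constant depending on $K$.

\begin{definition}[\textbf{Groups, marks and cost}]
Join two vertices of a pinning $\tau$ if they are within distance $g$. The restrictions of $\tau$ to the resulting components are its \emph{groups}. A vertex $x\in\dom\tau$ is \emph{marked} if it is the least vertex of $\dom\tau\cap B_\ell(x)$ and its group is not contained in $B_\ell(x)$. We write $\mk(\tau)$ for the number of marked vertices. The \emph{cost} of $\tau$ is
\[
c(\tau)=\ell|\tau|+g\mk(\tau).
\]
\end{definition}

Marks and cost are additive over groups. Whether $x$ is marked depends only on $\dom\tau\cap B_{2g}(x)$, since a group that leaves $B_\ell(x)$ does so by a step of length at most $g$.

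Let $\pack_a(\tau)$ be the largest number of vertices of $\tau$ whose pairwise distances exceed $a$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[(a)] A group $\Gamma$ lies in a connected subgraph of $H$ with at most $c(\Gamma)$ vertices.
\item[(b)] $\mk(\tau)\le4\bigl(\pack_\ell(\tau)-\pack_{5g}(\tau)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Split $\Gamma$ into components by joining vertices within distance $\ell$. If there is more than one component, the least vertex of each is marked. So $\Gamma$ is connected by at most $|\Gamma|-1$ paths of length at most $\ell$ and at most $\mk(\Gamma)$ paths of length at most $g$.

(b) For a group $\Gamma$, put $p=\pack_\ell(\Gamma)$ and $p'=\pack_{5g}(\Gamma)$. Marked vertices are more than $\ell$ apart, and $p\ge2$ if there is one. Thus $\mk(\Gamma)\le2(p-1)$.

Suppose $p'\ge2$, and take a set attaining $p'$. Since $\Gamma$ is connected by steps of length at most $g$, each point of this set has a companion in $\Gamma$ at a distance in $(g,2g]$. The points and their companions are pairwise more than $g$ apart, so $p\ge2p'$. Hence $p\ge2p'-1$ in all cases, and $\mk(\Gamma)\le4(p-p')$.

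Now sum over groups. The values $p$ add up to $\pack_\ell(\tau)$, and the values $p'$ add up to at least $\pack_{5g}(\tau)$.
\end{proof}

For a history, a scale $j$ and an \emph{offset} $o\in\{1,\dots,\rho_j\}$, put $\mathcal T_{j,o}=\{o,o+\rho_j,o+2\rho_j,\dots\}$ and
\[
X_{j,o}=\sum_{t\in\mathcal T_{j,o}}|\tau_t|,\qquad
Y_{j,o}=\sum_{t\in\mathcal T_{j,o}}\mk_j(\tau_t).
\]

\begin{lemma}[\textbf{A good scale}]\label{lem:scale}
Every history of volume at most $m$ has a scale $j$ such that $g_jY_{j,o}\le m/K$ for all offsets $o$.
\end{lemma}

\begin{proof}
Set $\tau_t=\tau_0$ for $t<0$. By Lemma~\ref{lem:round}(b), each vertex of $\tau_{t+i}$ is within distance $i$ of $\tau_t$. Hence
\begin{equation}\label{eq:persist}
\pack_{a+2i}(\tau_{t+i})\le\pack_a(\tau_t)\qquad(a,i\ge0).
\end{equation}
Put $E_j=\sum_{t\ge0}\bigl(\pack_{\ell_j/2}(\tau_t)-\pack_{6g_j}(\tau_t)\bigr)$. All summands are nonnegative. Since $6g_j=\ell_{j+1}/2$, the sum over $j$ telescopes, and $\sum_jE_j\le m$. Fix $j$ with $E_j\le m/(49K^2)$.

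Let $0\le i<\ell/4$. By Lemma~\ref{lem:geom}(b) and~\eqref{eq:persist},
\[
\mk(\tau_t)\le4\bigl(\pack_{\ell/2}(\tau_{t-i})-\pack_{6g}(\tau_{t+\rho-i})\bigr).
\]
Sum over $t\in\mathcal T_{j,o}$, shifting the first term by one period. The term left over is $\pack_{\ell/2}(\tau_{o-i})\le|B_\rho(v)|\le\Lambda^\rho$. So
\[
Y_{j,o}\le4\Lambda^\rho+4\sum_{t\in\mathcal T_{j,o}}\bigl(\pack_{\ell/2}(\tau_{t+\rho-i})-\pack_{6g}(\tau_{t+\rho-i})\bigr).
\]
The times $t+\rho-i$ are positive and are distinct for distinct pairs $(t,i)$. Averaging over $i$ gives $Y_{j,o}\le4\Lambda^\rho+16E_j/\ell$. Therefore
\[
gY_{j,o}\le4g\Lambda^\rho+\frac{48m}{49K}\le\frac mK.\qedhere
\]
\end{proof}

For each $j$, let $o_j$ be the least offset that minimizes $X_{j,o}$. The \emph{mode} of a history of volume at most $m$ is the pair $(j,o_j)$, where $j$ is least with $g_jY_{j,o_j}\le m/K$. It exists by Lemma~\ref{lem:scale}. A history of mode $(j,o)$ satisfies
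\begin{equation}\label{eq:budget}
X_{j,o}\le\frac m{\rho},\qquad\sum_{t\in\mathcal T_{j,o}}c(\tau_t)\le\frac{2m}K.
\end{equation}
The number of modes is a constant, so we may sum over the histories of each mode separately.

\section{Summing over histories}\label{sec:sum}

Fix a mode $(j,o)$, and write $\ell,\rho,g$ for the parameters of scale $j$. Call a quantity \emph{small} if it is at most $C_KC^{m/K}$, where $C$ and $C_K$ are constants and $C$ does not depend on $K$. Every polynomial in $m$ is small, even if its degree depends on $K$. A product of an absolutely bounded number of small quantities is small.

\subsection{Tiles}

Let $t_0=0$ and $t_i=o+(i-1)\rho$ for $i\ge1$. The $i$th \emph{slab} runs from time $t_i$ to time $t_{i+1}$.

The \emph{record} of a history is the vector consisting of:
\begin{itemize}
\item its volume;
\item the numbers $X_{j',o'}$ for all $j'\le j$ and all $o'$;
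\item the numbers $Y_{j',o'}$ for all $j'<j$ and all $o'$, together with $Y_{j,o}$.
\end{itemize}
The record has a constant number of entries, and it determines whether the mode is $(j,o)$. Each entry is a sum over times. The record of a sequence $(\tau_t)_{t_i\le t\le t_{i+1}}$ collects the contributions of the times $t_i\le t<t_{i+1}$. We give it one additional entry, the \emph{output size} $|\tau_{t_{i+1}}|$.

\begin{definition}[\textbf{Tile}]
A \emph{tile} is a tuple $P=(i,\Gamma,\Gamma',U,s)$ with the following components.
\begin{itemize}
\item The \emph{layer} $i$ lies in $\{0,\dots,m\}$.
\item The \emph{input} $\Gamma$ is a pinning with exactly one group. If $i=0$, then $\Gamma=\tau_0$.
\item The \emph{output} $\Gamma'$ is a pinning, and $U$ is a subset of $\dom\Gamma'$.
\item $s$ is a record whose entries are at most $m$.
\end{itemize}
We require that $\dom\Gamma\cup\dom\Gamma'$ lie in a connected subgraph of $H$ with at most $9m/K$ vertices. The \emph{weight} $W(P)$ is the sum of $\prod_tT(\tau_t,\tau_{t+1})$ over the sequences that cross slab $i$ from $\Gamma$ to $\Gamma'$ and have record $s$. Tiles of weight zero are discarded.
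\end{definition}

\begin{lemma}\label{lem:weights}
The tiles and their weights can be listed in time $n$ times a small quantity.
\end{lemma}

\begin{proof}
A connected set of at most $a$ vertices containing a given vertex is covered exactly by a walk of length $2a$ from that vertex, with pauses allowed. So there are at most $\Lambda^{2a}$ such sets. Each carries at most $((q+1)(2q+1))^a$ choices of $(\Gamma,\Gamma',U)$. Taking $a=\lfloor9m/K\rfloor$ bounds the number of candidate tiles.

To compute $W(P)$, expand $T$ into its steps. There are at most $\chi\rho$ steps, and they involve only the $O_K(m)$ vertices within distance $\rho$ of $\Gamma$. Encode the state of each such vertex after each step with a constant number of bits. The weight of a sequence of steps is a product of one factor for each pair consisting of a vertex and a step. This factor is a coefficient from Lemma~\ref{lem:erase} if the vertex is erased in that step, and is $1$ otherwise. All factors have a constant common denominator and bounded numerators. For each factor, add an auxiliary integer that must lie between $1$ and the absolute value of the numerator.

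A Boolean circuit of size $O_K(m)$ can check these ranges, the endpoints $\Gamma$ and $\Gamma'$, and the consistency of consecutive steps. It can also compute the parity of the number of negative factors, and the record. Indeed, marks depend on balls of constant radius, and $O_K(m)$ bits can be added by a circuit of size $O_K(m)$.

Up to a known power of the denominator, $W(P)$ is the number of accepted inputs of even parity minus the number of odd parity. Theorem~\ref{thm:sat}, with $\zeta$ sufficiently small in terms of $K$, computes both numbers in time $O_K(2^{m/K})$.
\end{proof}

\subsection{Trees of tiles}

A \emph{tree} has a tile of layer $0$ at its root. Each of its tiles $(i,\Gamma,\Gamma',U,s)$ has exactly one child for each $x\in U$. That child is a tile of layer $i+1$ whose input has least vertex $x$. The weight of a tree is the product of the weights of its tiles, and its record is the sum of their records.

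A tree is \emph{separated} if the inputs at any two positions in the same layer are more than $g$ apart. Its \emph{overlap} is
\[
\sum_{P,\tilde P}|\Gamma'_P\cap\Gamma_{\tilde P}|,
\]
where the sum is over all pairs of its tiles with $\tilde P$ one layer after $P$.

Call a record $s$ \emph{accepted} if its volume is at most $m$, it specifies the mode $(j,o)$, and its output size and its entry $X_{j,o}$ have a common value $k(s)\le m/\rho$. In a tree with this record, the outputs have total size $k(s)$, and so do the inputs other than that of the root.

\begin{lemma}\label{lem:trees}
A separated tree with accepted record $s$ has overlap at most $k(s)$. The total weight of the histories of volume at most $m$ and mode $(j,o)$ equals the total weight of the separated trees that have an accepted record $s$ and overlap exactly $k(s)$.
\end{lemma}

\begin{proof}
Consider such a history. During slab $i$, the descendants of different groups of $\tau_{t_i}$ stay more than $g-2\rho=\rho$ apart. By Lemma~\ref{lem:round}(c), the weight of the slab factors over these groups. The record of the slab is additive over them, because $\rho\ge2g_{j'}$ for $j'<j$, and marks of scale $j$ are counted only at the times $t_i$.

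For each group $\Gamma$ of $\tau_{t_i}$, let $\Gamma'$ be its descendant at time $t_{i+1}$ and let $s$ be its record. Let $U$ consist of the vertices of $\Gamma'$ that are least in their group of $\tau_{t_{i+1}}$.

We check the size requirement for this tile. A vertex marked in $\Gamma'$ is also marked in $\tau_{t_{i+1}}$, since the other descendants are more than $\rho\ge\ell$ away. So~\eqref{eq:budget} gives $c(\Gamma),c(\Gamma')\le2m/K$; for the root we use $c(\tau_0)=\ell$ and $m\ge m_0$. By Lemma~\ref{lem:geom}(a), $\Gamma$ lies in a connected subgraph $Q$ with at most $2m/K$ vertices. The groups of $\Gamma'$, say $p$ of them, lie in connected subgraphs with at most $2m/K$ vertices in total.

Join each of these groups to $\Gamma$ by a path of length at most $\rho$. The ends of the paths in $\Gamma$ are pairwise more than $\rho$ apart. If $p\ge2$, the balls of radius $\rho/2$ about these ends are disjoint, and each contains at least $\rho/2$ vertices of $Q$. Then $p\rho\le4m/K$. In all cases we have used at most $8m/K+\rho\le9m/K$ vertices.

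These tiles form a separated tree with an accepted record $s$ and overlap $k(s)$. The parent of a tile is the tile whose output contains the least vertex of its input.

Conversely, take a separated tree with an accepted record $s$. The inputs in layer $i$ are the groups of their union $\tau^{(i)}$, and the outputs in layer $i$ have disjoint domains. The overlap therefore counts, over all $i$, the vertex-spin pairs common to $\tau^{(i+1)}$ and the outputs of layer $i$. It is at most $k(s)$, with equality exactly when the outputs of every layer $i$ make up $\tau^{(i+1)}$.

In that case, choose for each tile one of the sequences counted by its weight, and take unions. This produces exactly the histories that the above construction assigns to the tree, each once and with its correct weight. The same factorization shows that discarding tiles of weight zero does not change the total.
\end{proof}

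The next lemma shows that little is lost by dropping the conditions on separation and overlap.

\begin{lemma}\label{lem:mass}
The sum of the absolute weights of all trees with an accepted record is small.
\end{lemma}

\begin{proof}
We have $b^{|\tau|}\le\Phi(\tau)\le2^{|\tau|}$. For fixed $i$ and $\Gamma$, Lemma~\ref{lem:round}(a) and the bound $2^{|\Gamma'|}$ on the number of sets $U$ give
\begin{equation}\label{eq:row}
\sum_{\Gamma',U,s}|W(i,\Gamma,\Gamma',U,s)|\,(b/2)^{|\Gamma'|}\le2^{|\Gamma|}.
\end{equation}
Put $C_0=\Lambda^2(q+1)$ and $z=1/(4C_0)$. By Lemma~\ref{lem:geom}(a), at most $C_0^a$ groups have cost $a$ and a given least vertex. Since $|\Gamma|\le c(\Gamma)$, the sum of $z^{c(\Gamma)}2^{|\Gamma|}$ over the groups with a given least vertex is at most $\sum_{a\ge1}2^{-a}=1$.

Give each tile the modified weight $|W(P)|(b/2)^{|\Gamma'|}z^{c(\Gamma)}$, omitting the last factor in layer $0$. By~\eqref{eq:row}, the tiles with a given layer $i\ge1$ and a given least input vertex have total modified weight at most $1$. By downward induction on $i$, so do the subtrees rooted at such tiles. Hence all trees together have modified weight at most $2$.

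In a tree with an accepted record, the outputs have total size at most $m/K$. The inputs other than that of the root have total cost $\ell X_{j,o}+gY_{j,o}\le2m/K$. The required sum is therefore at most $2(2/b)^{m/K}z^{-2m/K}$.
\end{proof}

\subsection{Compression}

Let $\mathcal P$ be a finite set, and let $J:\mathcal P\times\mathcal P\to[0,1]$ be symmetric. For multisets $S,S'$ of elements of $\mathcal P$, let $J(S)$ be the product of $J$ over the unordered pairs of positions in $S$, and let $J(S,S')=\prod_{P\in S,P'\in S'}J(P,P')$. For a polynomial $F=\sum_SF_Sy^S$ in variables $(y_P)_{P\in\mathcal P}$, put
\[
\langle F\rangle=\sum_SF_S\,J(S).
\]

We use arithmetic circuits in which each gate is a variable, a product of two earlier gates, or a rational linear combination of at most two earlier gates. The \emph{absolute circuit} has every coefficient replaced by its absolute value. A \emph{parse tree} of a gate is obtained by unfolding the circuit from that gate, keeping both inputs of each product and one input of each linear combination. A gate is \emph{exclusive} if $J(S,S')=0$ for any two monomials $S,S'$, equal or not, that it produces in the absolute circuit.

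\begin{lemma}[\textbf{Compression}]\label{lem:compress}
Suppose $F$ is computed by a circuit with $N$ gates, all exclusive, whose parse trees have at most $h$ nodes. Suppose the absolute circuit has output at most $M$ when all variables equal $1$, where $M\ge1$. Then $\langle F\rangle$ can be computed deterministically with additive error $\xi\in(0,1)$, using
\[
O\bigl(N^2h^{11}(M/\xi)^{10}\bigr)
\]
arithmetic operations, comparisons and evaluations of $J$.
\end{lemma}

The proof is given in Appendix~\ref{app}. We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps'=b\eps/(4n)$, and let $m$ be the least integer with $m\ge m_0$ and $2\kappa^m\le\eps'/2$. By Lemma~\ref{lem:trunc}, it suffices to compute the total weight of the histories of volume at most $m$ with error $\eps'/2$. The number of modes and accepted records is small. So fix a mode and an accepted record $s_*$, and put $k=k(s_*)$.

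\emph{Pairwise interactions.} Let $\mathcal P$ be the set of tiles, and let $\omega\in[0,1]$. Define $J_\omega(P,\tilde P)$ as follows.
\begin{itemize}
\item For tiles in the same layer, it is the indicator that their inputs are more than $g$ apart.
\item If $\tilde P$ is one layer after $P$, it is $\omega^{|\Gamma'_P\cap\Gamma_{\tilde P}|}$, with $0^0=1$. The value for the reverse order is the same.
\item In all other cases it is $1$.
\end{itemize}
Let $F$ be the sum of $\prod_PW(P)y_P$ over all trees with record $s_*$, and let $f(\omega)=\langle F\rangle$ for $J=J_\omega$. By Lemma~\ref{lem:trees}, $f$ is a polynomial of degree at most $k$, and we need its coefficient of $\omega^k$. If $k=0$, this is $f(1)$. Otherwise it is
\[
\sum_{i=0}^k\frac{(-1)^{k-i}k^k}{i!\,(k-i)!}\,f(i/k).
\]
The absolute values of these coefficients add up to at most $(2e)^k$, which is small because $k\le m/K$. It therefore suffices to make a small number of evaluations of $f$, each with an error $\xi$ such that $\eps'/\xi$ is small.

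\emph{The circuit.} Let $F_{i,x,s}$ be the generating polynomial of the subtrees with record $s$ whose top tile has layer $i$ and least input vertex $x$. For a tile $P$ of layer $i$ with $U_P=\{x_1<\dots<x_r\}$, let $F_{P,a,s}$ be the corresponding polynomial for $P$ together with subtrees below $x_1,\dots,x_a$. Then $F_{P,0,s}$ is $W(P)y_P$ if $s$ is the record of $P$, and is zero otherwise. Moreover,
\[
F_{P,a,s}=\sum_{s'+s''=s}F_{P,a-1,s'}\,F_{i+1,x_a,s''},\qquad
F_{i,x,s}=\sum_PF_{P,|U_P|,s},
\]
where the last sum is over the tiles with layer $i$ and least input vertex $x$. We keep only records with entries at most $m$, and we implement sums by balanced binary trees. This gives a circuit for $F=F_{0,v,s_*}$.

By Lemma~\ref{lem:weights}, its size $N$ is $n$ times a small quantity. Every tile has volume at least $1$, so a parse tree involves at most $m$ tiles and has $O(m\log N)$ nodes. This is small, since $\log n=O(m)$. For each gate there are a layer $i$ and a vertex $x$ such that every monomial of the gate contains a tile with layer $i$ and least input vertex $x$. Two such tiles have $J_\omega=0$, so every gate is exclusive. Finally, $M$ is small by Lemma~\ref{lem:mass}.

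\emph{Running time.} By Lemma~\ref{lem:compress}, one marginal takes $n^2(\eps')^{-10}$ times a small number of operations. An evaluation of $J_\omega$ takes time polynomial in $m$. All numbers that occur have bit length polynomial in $m$. Indeed, tile weights have $O_K(m)$ bits over a common denominator, and Appendix~\ref{app} only forms sums of products of polynomially many tile weights, values of $J_\omega$ and reciprocals of the list length.

By Section~\ref{sec:reduce}, the total time is thus
\[
n^3(n/\eps)^{10}\cdot C_KC^{m/K},
\]
where $C$ does not depend on $K$. We also have $m\le m_0+C'\log(2n/\eps)$, where $C'$ does not depend on $K$. Fix $K$ so large that $C^{m/K}=O(n/\eps)$. The running time is then $O((n/\eps)^{14})$.
\end{proof}

\section{The hard core and monomer-dimer models}

Both models are permissive, because a vertex or an edge can always be left unoccupied. It remains to check influence decay. The arguments are standard; compare~\cite{CLV20,Eft} for the first and~\cite{CG} for the second.

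\begin{proof}[Proof of Corollary~\ref{cor:hc}]
The maximum degree is at most $c\Delta$. A feasible pinning leaves a hard core model on an induced subgraph. Let $u$ be a vertex of this subgraph, and let $R_u$ be the ratio of the probabilities that $u$ is occupied and unoccupied. Give each vertex $w$ its own activity $\lambda_w$. For $w\ne u$,
\[
\frac{\partial\log R_u}{\partial\log\lambda_w}=\Pr[w\text{ occupied}\mid u\text{ occupied}]-\Pr[w\text{ occupied}\mid u\text{ unoccupied}].
\]
By Weitz's theorem~\cite{Wei}, $R_u$ is computed by the recurrence $R_x=\lambda_x\prod_y(1+R_y)^{-1}$ on a subtree of the tree of self-avoiding walks from $u$, where $y$ ranges over the children of $x$. Put $p_x=R_x/(1+R_x)$. By the chain rule, the total influence of $u$ on the vertices at distance $R$ is at most
\[
\sum_{\ell\ge R}\ \sum_{x_0,\dots,x_\ell}p_{x_1}\cdots p_{x_\ell},
\]
where the inner sum is over paths from the root of this tree.

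We use the following result of~\cite[Lemmas 3.3, 4.1 and 4.3]{SSSY}. For $\lambda<\lambda_c(\Delta)$, there are $\alpha<1/\Delta$ and $a\in(1,2]$ such that, in the coordinates $\sinh^{-1}\sqrt{R_x}$, the recurrence is $\alpha^{1/a}$-Lipschitz with respect to the $\ell_a$ norm, for every number of children. In these coordinates its partial derivatives are $-\sqrt{p_xp_y}$. So, with $a'$ conjugate to $a$, we have $\sum_y(p_xp_y)^{a'/2}\le\alpha^{a'/a}$ at every node $x$.

Iterating this inequality and applying H\"older's inequality gives
\[
\sum_{x_0,\dots,x_\ell}\prod_{i=1}^\ell\sqrt{p_{x_{i-1}}p_{x_i}}\le\bigl(\alpha^\ell N(u,\ell)\bigr)^{1/a}\le\bigl(c(\alpha\Delta)^\ell\bigr)^{1/a}.
\]
Since $p_{x_0}\ge b$, each product here is at least $\sqrt b\,p_{x_1}\cdots p_{x_\ell}$. The influence therefore decays exponentially, and Theorem~\ref{thm:main} applies. For the last assertion, use $N(v,\ell)\le d(d-1)^{\ell-1}$.
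\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:md}]
The model is the hard core model on the line graph, which has bounded degree and $O(n)$ vertices. A feasible pinning leaves a monomer-dimer model on a subgraph. Changing an edge $xy$ from unoccupied to occupied amounts to deleting $x$ and then $y$ from the remaining graph.

We couple the models on a graph $G'$ and on $G'-x$ by revealing the partner of $x$ in $G'$. With probability at least $1/(1+\gamma d)$ there is none, and the two matchings can be taken equal. If the partner is $x'$, it remains to couple the models on $G'-x$ and $G'-x-x'$, and we repeat. The disagreements form a path from $x$, which has length at least $\ell$ with probability at most $\beta^\ell$, where $\beta=\gamma d/(1+\gamma d)$.

An edge at distance $R$ from $xy$ in the line graph cannot occur before position $R$ on such a path. So the model has influence decay $\delta(R)=2\beta^R/(1-\beta)$, and Theorem~\ref{thm:main} applies.
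\end{proof}

\section{Concluding remarks}

On graphs of bounded degree, the rate of decay of correlations need not appear in the exponent of deterministic counting. We have not optimized the value $14$; the proof gives $O(n^3(n/\eps)^{10+\zeta})$ for every $\zeta>0$. It is natural to ask whether the randomized bound $\tilde O(n^2/\eps^2)$ can be matched.

Our constant factor grows very quickly with the degree and the correlation length. For this reason, the theorem gives neither an FPTAS at the critical activity of the hard core model nor an FPTAS for matchings in all graphs. For the latter, the best published running time that we know of is quasipolynomial~\cite{YZ}. A polynomial dependence on these parameters would settle both problems.

Finally, subexponential counting is needed only for tiles with large inputs, which arise when many pinned vertices crowd into a small region. We do not know whether these tiles can be handled without Theorem~\ref{thm:sat}.

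\appendix

\section{Proof omitted from Section~\ref{sec:sum}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
For a gate $G$, let $a_G$ be its value in the absolute circuit when all variables equal $1$. Gates with $a_G=0$ can be removed. Put $L=\lceil(hM/\xi)^2\rceil$.

We process the gates in topological order. Each gate $G$ is replaced by a \emph{list}, which is a sum of $L$ terms $\pm(a_G/L)y^S$ in which each $S$ is a monomial of $G$ in the absolute circuit. In the absolute circuit we use the same list with all signs positive. These replacements preserve all the values $a_G$. A variable is replaced by $L$ equal terms, with no error.

Suppose that all gates before $G$ have been processed. Expanding the lists of its inputs, without collecting terms, writes $G$ as $\sum_jc_jy^{S_j}$. There are $O(L^2)$ terms, and $\sum_j|c_j|=a_G$.

\emph{The effect of changing one gate.} Replace $G$ in the current circuit by a new variable $Y$, and write the output as $F_0+YF_1+Y^2F_2+\cdots$. Let $\bar F_1$ be the coefficient of $Y$ in the current absolute circuit, and put $o_G=\bar F_1(1,\dots,1)$. The coefficients of $\bar F_1$ bound the absolute values of those of $F_1$.

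Substitute any combination $\sum_jc'_jy^{S_j}$ for $Y$. Since $G$ is exclusive, the powers $Y^k$ with $k\ge2$ contribute nothing to $\langle\cdot\rangle$. Put $\phi_j(C)=J(S_j)J(S_j,C)$. Changing the coefficients from $c_j$ to $c_j'$ then changes the value of $\langle\cdot\rangle$ at the output by
\begin{equation}\label{eq:change}
\sum_C(F_1)_C\,J(C)\sum_j(c_j'-c_j)\phi_j(C).
\end{equation}
Define the semidefinite inner product $(\phi,\psi)=\sum_C(\bar F_1)_C\,\phi(C)\psi(C)$. Then $\|\phi_j\|^2\le o_G$. By Cauchy--Schwarz, the absolute value of~\eqref{eq:change} is at most
\[
\sqrt{o_G}\,\Bigl\|\sum_j(c_j'-c_j)\phi_j\Bigr\|.
\]

\emph{Computing inner products.} The number $(\phi_j,\phi_{j'})$ equals $J(S_j)J(S_{j'})$ times the value of $\bar F_1$ at the point $y_P=J(S_j,P)J(S_{j'},P)$. We obtain this value by evaluating the current absolute circuit modulo $Y^2$. Monomials have degree at most $h$, so this takes $O(NLh)$ operations. All $O(L^4)$ inner products take $O(NL^5h)$ operations.

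\emph{Choosing the list.} This is the greedy form of Maurey's sampling argument, as used in~\cite{YZ}. Let $\psi$ be the random vector that equals $\operatorname{sign}(c_j)\phi_j$ with probability $|c_j|/a_G$, and let $\bar\psi$ be its mean. For every vector $e$,
\[
\mathbb E\|e+\psi-\bar\psi\|^2\le\|e\|^2+o_G.
\]
Start with $e=0$. Choose a value of $\psi$ that minimizes $\|e+\psi-\bar\psi\|$, add $\psi-\bar\psi$ to $e$, and repeat $L$ times. At the end, $\|e\|^2\le Lo_G$. The inner products determine these choices in $O(L^5)$ further operations.

The chosen terms, each with weight $a_G/L$, form the list for $G$. They satisfy
\[
\Bigl\|\sum_j(c_j'-c_j)\phi_j\Bigr\|=\frac{a_G\|e\|}L\le a_G\sqrt{o_G/L}.
\]
So the change~\eqref{eq:change} has absolute value at most $a_Go_G/\sqrt L$.

\emph{The total error.} The processed gates do not depend on $G$, and their values at the all-ones point are unchanged. Thus $o_G$ has the same value as in the original circuit. There, $a_Go_G$ is the total absolute weight of the parse trees of the output that use $G$ exactly once. Hence $\sum_Ga_Go_G\le hM$, and the total error is at most $hM/\sqrt L\le\xi$.

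When the output gate has been processed, we evaluate $\langle\cdot\rangle$ on its list directly. The total number of operations is $O(N^2L^5h)=O(N^2h^{11}(M/\xi)^{10})$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AJ} K. Anand and M. Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.} 51, 2022.
\bibitem{Bar} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem{BGKNT} M. Bayati, D. Gamarnik, D. Katz, C. Nair and P. Tetali. Simple deterministic approximation algorithms for counting matchings. STOC 2007.
\bibitem{CFGZZ} X. Chen, W. Feng, H. Guo, X. Zhang and Z. Zou. Deterministic counting from coupling independence. arXiv:2410.23225.
\bibitem{CG} Z. Chen and Y. Gu. Fast sampling of $b$-matchings and $b$-edge covers. SODA 2024.
\bibitem{CLMM} Z. Chen, K. Liu, N. Mani and A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. FOCS 2023.
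\bibitem{CLV20} Z. Chen, K. Liu and E. Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. FOCS 2020.
\bibitem{CLV21} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.
\bibitem{Cla} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, hexagonmath.org/pdf/2610.00577, October 2026.
\bibitem{DT} E. Davies and B. Tan. Perfect marginal sampling throughout strict tree uniqueness. arXiv:2612.19537.
\bibitem{Eft} C. Efthymiou. On sampling two spin models using the local connective constant. Preprint.
\bibitem{FGWWY} W. Feng, H. Guo, C. Wang, J. Wang and Y. Yin. Towards derandomising Markov chain Monte Carlo. FOCS 2023.
\bibitem{KPSXZ} M. Kundu, F. Panolan, S. Saurabh, J. Xue and M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668.
\bibitem{LSZ} D. Lokshtanov, S. Saurabh and M. Zehavi. Efficient computation of representative weight functions with applications to parameterized counting. SODA 2021.
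\bibitem{Moi} A. Moitra. Approximate counting, the Lov\'asz local lemma, and inference in graphical models. \emph{J. ACM} 66, 2019.
\bibitem{Ope} OpenAI. The Exponential Time Hypothesis is false. Preprint, github.com/openai/math, October 2026.
\bibitem{PR} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46, 2017.
\bibitem{Ring} A refutation of \#ETH via Ring CSPs, and its algorithmic consequences. arXiv:2612.34699.
\bibitem{SSSY} A. Sinclair, P. Srivastava, D. \v{S}tefankovi\v{c} and Y. Yin. Spatial mixing and the connective constant: Optimal bounds. \emph{Probab. Theory Related Fields} 168, 2017. Lemma numbers refer to the arXiv version of October 2014.
\bibitem{Sly} A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.
\bibitem{SS} A. Sly and N. Sun. The computational hardness of counting in two-spin models on $d$-regular graphs. FOCS 2012.
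\bibitem{SVV} D. \v{S}tefankovi\v{c}, S. Vempala and E. Vigoda. Adaptive simulated annealing: A near-optimal connection between sampling and counting. \emph{J. ACM} 56, 2009.
\bibitem{Wei} D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.
\bibitem{YZ} Y. Yin and X. Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.
\end{thebibliography}

\end{document}
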